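\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Critical norms and first singularities]{Growth of the critical norm and the shape of the first singularity for the nonlinear Klein--Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite-time blowup for the focusing, energy-subcritical Klein--Gordon and wave equations in dimensions $d\geq2$, with no symmetry assumption. We show that the scale-critical Sobolev and Lebesgue norms diverge at least logarithmically. In two dimensions we construct a scale-invariant Lyapunov functional for every conformal and super-conformal power. It implies that each singularity at the first blowup time has the profile of the ODE solution, and that the critical norms grow like a power.
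\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

This paper concerns singularities of solutions to the focusing Klein--Gordon equation
\begin{equation}\label{E:eqn}
\begin{cases}
u_{tt}-\Delta u+m^2u=|u|^pu\\
(u(0),u_t(0))\in H^1(\R^d)\times L^2(\R^d).
\end{cases}
\end{equation}
Here $u$ is real-valued, $d\geq2$, and $m\in[0,1]$, so the wave equation is included. The power is $p=\frac4{d-2s_c}$ with $0<s_c<1$. The scaling $u\mapsto r^{2/p}u(rt,rx)$ of the massless equation preserves the norms of $\dot H^{s_c}$ and $L^{pd/2}$, which are therefore called \emph{critical}. The case $s_c=\frac12$ is \emph{conformal}, and the range $s_c>\frac12$ is \emph{super-conformal}.

The flow conserves the integral of the energy density
\[
e=\tfrac12|\nabla_{t,x}u|^2+\tfrac{m^2}2u^2-\tfrac1{p+2}|u|^{p+2}.
\]
By a solution we mean a strong solution in the sense of Killip, Stovall, and Visan \cite{KSV}. We write $[0,T_*)$ for its maximal forward lifespan in $H^1\times L^2$.

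\begin{definition}[Blowup point]
Suppose $T_*<\infty$. We call $x_0\in\R^d$ a \emph{blowup point} if $(T_*,x_0)$ lies on the blowup surface, that is, if $u$ does not extend as a strong solution to any light cone $\{|x-x_0|\leq T'-t\}$ with $T'>T_*$.
\end{definition}

We now describe the results, in the order in which they are proved. Section~\ref{S:local} collects the facts from the local theory that we need. In Section~\ref{S:crit} we prove the following.

\begin{theorem}\label{T:log}
Let $d\geq2$ and $0<s_c<1$. There is a constant $c=c(d,p)>0$ such that every solution of \eqref{E:eqn} with $T_*<\infty$ obeys
\[
\|u(t)\|_{\dot H^{s_c}}\geq c\,|\log(T_*-t)|^{\frac12}\qtq{and}
\|u(t)\|_{L^{pd/2}}\geq c\,|\log(T_*-t)|^{\frac2{pd}}
\]
for all $t$ sufficiently close to $T_*$.
\end{theorem}

The model for this statement is the logarithmic lower bound of Merle and Rapha\"el \cite{MR} for radial solutions of the Schr\"odinger equation. Motivated by that work, \cite{KSV} showed that $\|u\|_{\dot H^{s_c}}+\|u_t\|_{H^{s_c-1}}$ is unbounded near $T_*$. That result requires $s_c>\frac1{2d}$, and also radial data if $s_c<\frac12$. For radial waves in $\R^3$, Duyckaerts and Yang \cite{DY} proved that a critical norm tends to infinity, and asked for an explicit lower bound in the spirit of \cite{MR}. Theorem~\ref{T:log} gives one, in every dimension and without symmetry. It involves $u$ alone, not $u_t$.

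As in \cite{MR}, the logarithm counts scales: we bound a weighted $L^2$ norm of $u(t)$ from below at each length between $T_*-t$ and a fixed constant. The proof uses no compactness. It is a quantitative form of Levine's concavity argument \cite{Levine}, localized to a region that expands much faster than light.

The rest of the paper treats two space dimensions, where we identify the singularity completely. Let $\kappa=[2(p+2)/p^2]^{1/p}$, so that $\pm\kappa(T_*-t)^{-2/p}$ solve the ODE $u_{tt}=|u|^pu$.

\begin{theorem}\label{T:ode}
Let $d=2$ and $4\leq p<\infty$, that is, $\frac12\leq s_c<1$. Suppose $T_*<\infty$ and let $x_0$ be a blowup point. Then for one choice of sign, all $R>0$, and all $\mu<\frac2p$,
\[
\bigl\|\tau^{\frac2p}u(t,x_0+\tau y)\mp\kappa\bigr\|_{H^1(|y|<R)}
+\bigl\|\tau^{\frac2p+1}u_t(t,x_0+\tau y)\mp\tfrac2p\kappa\bigr\|_{L^2(|y|<R)}=O(\tau^\mu)
\]
as $\tau=T_*-t\to0$.
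\end{theorem}

As a consequence, the logarithm in Theorem~\ref{T:log} can be replaced by a power. Note that $pd/2=p$ when $d=2$.

\begin{theorem}\label{T:power}
Let $d=2$ and $4\leq p<\infty$. If $T_*<\infty$ and $\theta<\frac4{p(p+2)}$, then
\[
\|u(t)\|_{\dot H^{s_c}}\gtrsim\|u(t)\|_{L^p}\geq(T_*-t)^{-\theta}
\]
for all $t$ sufficiently close to $T_*$.
\end{theorem}

Theorem~\ref{T:ode} is an analogue of the theorem of Giga and Kohn \cite{GK} for the heat equation. For waves, Caffarelli and Friedman \cite{CF} obtained ODE behaviour under positivity conditions on the data. When $s_c\leq\frac12$, Merle and Zaag \cite{MZ1,MZ2} determined the blowup rate using the Lyapunov functional of Antonini and Merle \cite{AM}. They found the profile in one dimension \cite{MZ3}; see \cite{MZ4,Zaag} for sub-conformal powers in higher dimensions.

For $s_c>\frac12$ the functional of \cite{AM} is not available. The upper bounds of \cite{KSV} and of Hamza and Zaag \cite{HZ1,HZ2} are larger than the ODE rate, and Kaabi \cite{Kaabi} reaches that rate under an assumption on the shape of the solution. The ODE profile is known to be stable under small perturbations; see Donninger and Sch\"orkhuber \cite{DS} and Ostermann \cite{Ost}. Theorem~\ref{T:ode} makes no assumption on the size, sign, or symmetry of the data.

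The main ingredient, constructed in Section~\ref{S:Lyap}, is a scale-invariant Lyapunov functional in the super-conformal range. It is explained in \cite{KSV} that the functionals of \cite{AM,MZ2} come from the dilation identity, and that the other conformal conservation laws give nothing at higher regularity. Our multiplier is not conformal, and it is supported on the whole of space. Its time component is built from weights on light cones of all speeds $\geq1$. The resulting formula controls the full gradient of $(T_*-t)^{2/p}u$, and so forces this function to become constant. That step is carried out in Section~\ref{S:cone}. Section~\ref{S:rate} supplies the rate of convergence and proves Theorem~\ref{T:power}.

Some limitations should be stated. Because the multiplier sees all of space, we say nothing about later points on the blowup surface. Our proof of its positivity is specific to $d=2$, and for $d\geq3$ we obtain only Theorem~\ref{T:log}. We do not prove that the exponent in Theorem~\ref{T:power} is optimal.

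\subsection{Preliminaries}
We will use the abbreviations
\[
\nu=\tfrac2p,\qquad \gamma=2-2s_c,\qquad N=2+2\nu=d+\gamma,\qquad \Box=\Delta-\partial_t^2,
\]
and $\jp{x}=\sqrt{1+|x|^2}$. The ball of radius $R$ about the origin is $B_R$. For a spacetime vector field $X=(X^0,\vec X)$ we write $\dv X=\partial_tX^0+\nabla\cdot\vec X$.

Until the end of Section~\ref{S:Lyap}, constants implicit in $\lesssim$ depend only on $d$ and $p$. A subscript $u$, as in $C_u$ or $\lesssim_u$, permits dependence on $T_*$ and on the $H^1\times L^2$ norm of the data.

\section{Local theory.}\label{S:local}

From now on we reverse time. We set $T=T_*<\infty$ and replace $u(t)$ by $u(T-t)$. Thus $u$ is defined on $(0,T]\times\R^d$ and is singular at $t=0$.

\begin{lemma}[Lower bound at a blowup point]\label{L:lower}
There is at least one blowup point. At every blowup point $x_0$,
\begin{equation}\label{E:lower}
\int_{|x-x_0|\leq t}|\nabla_{t,x}u|^2+t^{-2}u^2\,dx\gtrsim t^{-\gamma}\qtq{for}0<t<\min\{1,T\}.
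\end{equation}
\end{lemma}

\begin{proof}
The inequality is \cite[Corollary 2.7]{KSV}. Outside a large ball the data are small. By local well-posedness \cite[Proposition 2.6]{KSV} and finite speed of propagation, $(u,u_t)$ therefore stays bounded in $H^1\times L^2$ outside a fixed compact set. If there were no blowup point, finitely many light cones would give the same bound on this compact set. The solution could then be continued past the blowup time.
\end{proof}

In two dimensions $H^1$ embeds in every $L^q$ with $2\leq q<\infty$, so $u\mapsto|u|^pu$ is a $C^1$ map from $H^1$ to $L^2$. The energy inequality, the contraction mapping principle, and finite speed of propagation then give the following standard fact. We write $\cH_R=H^1(B_R)\times L^2(B_R)$.

\begin{lemma}[The flow near the ODE solutions]\label{L:flow}
Let $d=2$, $R\geq2$, $t_1\in[1,2]$, and $\bar u=ct^{-\nu}$ with $c\in\{0,\pm\kappa\}$. Suppose the mass $m$ is small and the data at time $t_1$ are close in $\cH_R$ to those of $\bar u$. Then the solution exists for $\frac12\leq t\leq t_1$ and $|x|\leq R-(t_1-t)$. In the norm $L^\infty_t(H^1\times L^2)$ on this region, it is a $C^1$ function of the data, and it differs by $O(m^2)$ from the massless solution with the same data. All bounds are uniform in $t_1$.
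\end{lemma}

\section{Blowup of the critical norm}\label{S:crit}

All our estimates come from one identity. It combines the conservation of energy and momentum with the charge identity
\begin{equation}\label{E:charge}
\tfrac12\Box(u^2)=|\nabla u|^2-u_t^2+m^2u^2-|u|^{p+2},
\end{equation}
in such a way that the potential energy cancels. As in \cite[\S7]{KSV}, these laws hold for strong solutions in the sense of distributions. To a vector field $X$ we associate the following quadratic form in $\xi=(\xi_0,\vec\xi\,)$:
\begin{equation}\label{E:Q}
Q_X(\xi)=\tfrac1N(\dv X)\bigl(|\vec\xi\,|^2-\xi_0^2\bigr)+\xi_0\,(\partial_tX\cdot\xi)-\sum_{j=1}^d\xi_j\,(\partial_jX\cdot\xi).
\end{equation}

\begin{lemma}[Multiplier identity]\label{L:mult}
Let $X$ be $C^3$ and bounded together with its derivatives up to order three, locally uniformly in $t$. Then
\[
M_X(t):=\int X^0e+u_t\,\vec X\cdot\nabla u+\tfrac1{2(p+2)}\bigl[2(\dv X)uu_t-(\partial_t\dv X)u^2\bigr]\,dx
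\]
satisfies
\[
M_X'(t)=\int Q_X(\nabla_{t,x}u)+\Bigl[\tfrac{m^2}N\dv X+\tfrac1{2(p+2)}\Box\dv X\Bigr]u^2\,dx.
\]
\end{lemma}

\begin{proof}
By conservation of energy and momentum, the derivative of $\int X^0e+u_t\vec X\cdot\nabla u\,dx$ is
\[
\int(\dv X)(e-u_t^2)+u_t\,(\partial_tX\cdot\nabla_{t,x}u)-\sum_j\partial_ju\,(\partial_jX\cdot\nabla_{t,x}u)\,dx.
\]
By \eqref{E:charge} we have $e-u_t^2=\frac1N(|\nabla u|^2-u_t^2+m^2u^2)+\frac1{2(p+2)}\Box(u^2)$. Integrating the last term by parts gives the claim.
\end{proof}

For $X=2(p+2)\phi\,\partial_t$, the lemma reads
\begin{equation}\label{E:phi}
\begin{aligned}
&\frac d{dt}\int2(p+2)\phi e+2\phi_tuu_t-\phi_{tt}u^2\,dx\\
&\quad=\int\phi_t\bigl[(p+4)u_t^2+p|\nabla u|^2+pm^2u^2\bigr]-2(p+2)u_t\nabla\phi\cdot\nabla u+(\Box\phi_t)u^2\,dx.
\end{aligned}
\end{equation}
The flux term is harmless when $|\nabla\phi|\ll\phi_t$. To arrange this we use the length scale
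\[
\varrho(x)=\sqrt{r^2+\eps^2|x-x_0|^2},\qtq{which obeys}|\nabla\varrho|\leq\eps\qtq{and}|\nabla^2\varrho|\lesssim\eps^2/\varrho.
\]
Here $\eps\in(0,1)$ will be small, depending only on $d$ and $p$. The next estimate says that $u(\tau)$ controls the solution at all larger scales.

\begin{proposition}\label{P:weighted}
For $x_0\in\R^d$ and $0<2\tau\leq r\leq T/2$,
\[
\frac1r\int_{\tau+r/4}^{\tau+r/2}\!\!\int_{|x-x_0|\leq r}|\nabla_{t,x}u|^2+r^{-2}u^2\,dx\,dt\lesssim C_u+\int\frac{u(\tau,x)^2}{(r+|x-x_0|)^2}\,dx.
\]
\end{proposition}

\begin{proof}
We begin with a Hardy inequality. Let $P=4+\frac p2$ and $G(s)=s(1-s)_+^k$, where $k\geq4$ will be large. For $j>0$ and $f\in H^1(0,s_1)$ with $s_1<1$, expand $G\,(f'-\frac j{1-s}f)^2\geq0$ and integrate by parts. The boundary term at $s_1$ has a favourable sign, and we obtain
\[
\int_0^{s_1}Gf'^2\,ds\geq\int_0^{s_1}j\,[(k-j)s-1](1-s)^{k-2}f^2\,ds.
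\]
On the other hand, $G''=k[(k+1)s-2](1-s)^{k-2}$. The affine function
\[
Pj[(k-j)s-1]-k[(k+1)s-2]
\]
is positive on $[0,1]$ provided $Pj<2k$ and $Pj(k-j-1)>k(k-1)$. At $\vartheta=2/P$ we have $P\vartheta(1-\vartheta)=2-4/P>1$. So both conditions hold if $j=\vartheta k$, with $\vartheta$ slightly below $2/P$ and $k$ large. With this choice, for every $s_1>0$,
\begin{equation}\label{E:hardy}
\int_0^{s_1}PGf'^2-G''f^2\,ds\gtrsim\int_0^{s_1}(1-s)_+^{k-2}f^2\,ds.
\end{equation}

Now let $s=(t-\tau)/\varrho$ and $\phi=\int_0^sG$, and integrate \eqref{E:phi} over $[\tau,T]$. We have
\[
\phi_t=\varrho^{-1}G(s),\qquad|\nabla\phi|\leq\eps\phi_t,\qquad|\Delta\phi_t|\lesssim\eps^2\varrho^{-3}(1-s)_+^{k-2}.
\]
At $t=\tau$ we have $\phi=\phi_t=0$ and $\phi_{tt}=\varrho^{-2}$. At $t=T$, the derivatives $\phi_t$ and $\phi_{tt}$ vanish unless $\varrho\geq T/2$, so this boundary term is at most $C_u$.

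Apply \eqref{E:hardy} for each fixed $x$. For small $\eps$, the terms containing $\nabla\phi$ and $\Delta\phi_t$ can be absorbed. This leaves
\[
\int_\tau^T\!\!\int\phi_t|\nabla_{t,x}u|^2+\varrho^{-3}(1-s)_+^{k-2}u^2\,dx\,dt\lesssim C_u+\int\varrho^{-2}u(\tau)^2\,dx.
\]
On the region in the statement, $\varrho\sim r$ and $\frac16\leq s\leq\frac12$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:log}]
Translate a blowup point to the origin. By \eqref{E:lower}, the left side in Proposition~\ref{P:weighted} is $\gtrsim r^{-\gamma}$ when $r<1$. As $\gamma>0$, there is $r_1=r_1(u)\in(0,1)$ such that
\[
\int\frac{u(\tau,x)^2}{(r+|x|)^2}\,dx\gtrsim r^{-\gamma}\qtq{whenever}2\tau\leq r\leq r_1.
\]
Multiply by $r^{\gamma-1}$ and integrate in $r$. For small $\tau$ this gives
\[
\log\tfrac1\tau\lesssim\int K_\tau(x)\,u(\tau,x)^2\,dx,\qtq{where}K_\tau=\min\bigl\{(\tau+|x|)^{-2s_c},\,|x|^{-2}\bigr\};
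\]
here we used $0<\gamma<2$. The fractional Hardy inequality bounds the integral by a multiple of $\|u(\tau)\|_{\dot H^{s_c}}^2$. H\"older's inequality bounds it by
\[
\|K_\tau\|_{L^{d/(2s_c)}}\|u(\tau)\|_{L^{pd/2}}^2\lesssim\bigl(\log\tfrac1\tau\bigr)^{1-\frac4{pd}}\|u(\tau)\|_{L^{pd/2}}^2.
\]
Both assertions follow.
\end{proof}

We will also need an averaged upper bound. It follows from \eqref{E:phi} by the nonlinear test function method (cf. \cite{MP}).

\begin{lemma}\label{L:upper}
For all $x_0\in\R^d$ and $0<r\leq T/2$,
\[
\frac1r\int_{r/2}^r\int_{|x-x_0|\leq r}|\nabla_{t,x}u|^2+|u|^{p+2}+r^{-2}u^2\,dx\,dt\lesssim_ur^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Let $g\in C_c^\infty((\frac14,2))$ be nonnegative and equal to $1$ on $[\frac13,1]$. Fix an integer $k>N$ and put $\phi=\int_0^{t/\varrho}g^k$. Evaluating $g$ at $t/\varrho$, we have $\phi_t=\varrho^{-1}g^k$, $|\nabla\phi|\leq2\eps\phi_t$, and $|\Box\phi_t|\lesssim\varrho^{-3}g^{k-2}$. Integrating \eqref{E:phi} over $(0,T]$ gives
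\[
\iint\phi_t\bigl(|\nabla_{t,x}u|^2+m^2u^2\bigr)\,dx\,dt\lesssim C_u+\iint\varrho^{-3}g^{k-2}u^2\,dx\,dt.
\]
Pairing \eqref{E:charge} with $\phi_t$ shows that $\iint\phi_t|u|^{p+2}$ obeys the same bound. By Young's inequality,
\[
\varrho^{-3}g^{k-2}u^2\leq\delta\phi_t|u|^{p+2}+C_\delta\,\varrho^{-1-N}g^{k-N}.
\]
The first term is absorbed when $\delta$ is small. The second integrates to $\lesssim\int\varrho^{-N}dx\sim r^{-\gamma}$. Finally, $\phi_t\sim r^{-1}$ on the region in the statement, and $r^{-2}u^2\lesssim|u|^{p+2}+r^{-N}$.
\end{proof}

\section{Lyapunov functionals}\label{S:Lyap}

A scale-invariant monotonicity formula must be stationary on the ODE solution. This suggests rewriting Lemma~\ref{L:mult} in terms of $w=t^\nu u$. Let $Q^{\alpha\beta}_X$ denote the symmetric matrix of $Q_X$.

\begin{lemma}\label{L:ground}
Let $X$ be as in Lemma~\ref{L:mult}, and define
\[
Z_X=\frac{\dv X}N-\frac{X^0}t\qtq{and}\cP=\Box+\frac{N-2}t\partial_t+\frac N{t^2}.
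\]
Then $W_X(t):=M_X(t)+\frac\nu t\int Q_X^{00}u^2\,dx$ satisfies
\begin{equation}\label{E:W}
W_X'(t)=\int t^{-2\nu}Q_X(\nabla_{t,x}w)+\Bigl[\tfrac{m^2}N\dv X+\tfrac\nu2\cP Z_X\Bigr]u^2\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Summing over $\alpha=0,\dots,d$, we have
\[
Q_X(\nabla_{t,x}u)=t^{-2\nu}\Bigl[Q_X(\nabla_{t,x}w)-\tfrac\nu tQ_X^{0\alpha}\partial_\alpha(w^2)+\tfrac{\nu^2}{t^2}Q_X^{00}w^2\Bigr].
\]
Integrate the middle term by parts and use $\frac1{2(p+2)}=\frac\nu{2N}$. This yields \eqref{E:W} with $\frac12\cP Z_X$ replaced by
\[
\tfrac1t\partial_\alpha Q_X^{0\alpha}-\tfrac N{2t^2}Q_X^{00}+\tfrac1{2N}\Box\dv X.
\]
From \eqref{E:Q}, $Q_X^{00}=\partial_tX^0-\frac1N\dv X$ and $2Q_X^{0j}=\partial_tX^j-\partial_jX^0$. Hence $\partial_\alpha Q_X^{0\alpha}=\frac{N-2}{2N}\partial_t\dv X-\frac12\Box X^0$. Substituting $\frac1N\dv X=Z_X+X^0/t$ and
\[
\Box(X^0/t)=t^{-1}\Box X^0+2t^{-2}\partial_tX^0-2t^{-3}X^0,
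\]
we find that all terms containing $X^0$ cancel and that $\frac12\cP Z_X$ remains.
\end{proof}

We therefore seek a field, homogeneous of degree $\gamma$, with $\cP Z_X=0$ and $Q_X\geq0$. Let $S=t\partial_t+x\cdot\nabla$ be the dilation field. If $\Psi$ is homogeneous of degree $\gamma-1$, then
\begin{equation}\label{E:dil}
\begin{gathered}
\dv(\Psi S)=N\Psi,\qquad Z_{\Psi S}=0,\\
Q_{\Psi S}(\xi)=(\Psi_t\xi_0-\nabla\Psi\cdot\vec\xi\,)(t\xi_0+x\cdot\vec\xi\,).
\end{gathered}
\end{equation}
The choice $\Psi=(t^2-|x|^2)_+^{1/2-s_c}$ makes $Q_{\Psi S}$ a positive multiple of a square when $s_c<\frac12$. This is the multiplier behind the functional of \cite{AM}; see \cite[\S7]{KSV}. For $s_c>\frac12$ the sign is wrong. Instead, we will use a solution of $\cP Z=0$ that does not vanish, and employ \eqref{E:dil} only as a correction.

\emph{For the rest of the paper, $d=2$ and $p\geq4$.} Thus $0<\gamma=2\nu\leq1$ and $N=2+\gamma$.

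\begin{proposition}[The multiplier]\label{P:X}
There is a vector field $X\in W^{1,1}_{\mathrm{loc}}(\{t>0\})$, homogeneous of degree $\gamma$, with the following properties.
\begin{enumerate}
\item[(i)] $\cP Z_X=0$ in the sense of distributions.
\item[(ii)] $\dv X\geq0$ and $Q_X(\xi)\gtrsim t^{\gamma-1}\jp{x/t}^{-3}|\xi|^2$ almost everywhere.
\item[(iii)] For some $a>1$, at $t=1$ we have $X\in L^\infty$, $\nabla_{t,x}X\in L^a$, and $\jp x\dv X\in L^{2a}$. For $t\sim1$ and $|x|\geq2t$, the field $X$ is smooth and each of its derivatives, of any order $\geq0$, is $O(|x|^{-3})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: The main term.} With $r=|x|$ and $y=r/t$, define
\[
\phi(t,x)=\int_0^{\pi/2}\sin^2\theta\,\bigl(t^2-r^2\sin^2\theta\bigr)_+^{\gamma/2}\,d\theta=:t^\gamma h(y).
\]
Writing $A=t^2-r^2\sin^2\theta$, direct differentiation gives
\[
\sin^2\theta\,\Bigl[\partial_t^2-\tfrac{2+\gamma}t\partial_t-\partial_r^2-\tfrac3r\partial_r\Bigr]A_+^{\gamma/2}=-\gamma\,\partial_\theta\Bigl[\sin^3\theta\cos\theta\,A_+^{\gamma/2-1}\Bigr]
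\]
when $\operatorname{Re}\gamma>4$. Integrating in $\theta$, we obtain
\begin{equation}\label{E:EPD}
\bigl(\Box+\tfrac Nt\partial_t\bigr)(x\phi)=0.
\end{equation}
By analytic continuation in $\gamma$, this holds in the sense of distributions for all $\gamma>0$.

Homogeneity gives $Z_{\phi\partial_t}=-\frac1{Nt}\nabla\cdot(x\phi)$. Also $\cP(f/t)=t^{-1}(\Box+\frac Nt\partial_t)f$ for any $f$. Thus \eqref{E:EPD} implies $\cP Z_{\phi\partial_t}=0$.

For $y\neq1$ define $\Phi(y)$ and $\eta(y)$ by $\phi_t=t^{\gamma-1}\Phi$ and $-\phi_r=\eta\,\phi_t$. Then
\begin{equation}\label{E:Phi}
\Phi=\gamma\int_0^{\pi/2}\sin^2\theta\,(1-y^2\sin^2\theta)_+^{\frac\gamma2-1}\,d\theta\qtq{and}\Phi\,(1-y\eta)=\gamma h.
\end{equation}
Moreover, $\eta$ is the average of $y\sin^2\theta$ against the integrand in \eqref{E:Phi}. In particular $0\leq\eta\leq\min\{y,1/y\}$. For $y>1$, put $\zeta=\sqrt{y^2-1}$ and substitute $q^2=1-y^2\sin^2\theta$. This gives
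\begin{equation}\label{E:out}
\Phi=\frac\gamma{y^2}\int_0^1\frac{\sqrt{1-q^2}\;q^{\gamma-1}}{\sqrt{\zeta^2+q^2}}\,dq\qtq{and}1-y\eta=\overline{q^2},
\end{equation}
where the bar denotes the average against this integrand.

Near $y=1$ these formulas show that
\begin{equation}\label{E:sing}
\Phi\lesssim|1-y|^{\frac{\gamma-1}2}\log\tfrac1{|1-y|}\lesssim|1-y|^{\frac\gamma4-\frac12}.
\end{equation}
For $y>1$, both $y^3\Phi$ and $y^3h$ are analytic functions of $y^{-2}$, including at $y=\infty$. Finally, for $y\neq1$, equation \eqref{E:EPD} reduces to $(1-y^2)\Phi'=(3y-N\eta)\Phi$. Hence
\begin{equation}\label{E:ODE}
\bigl[(1-y^2)\Phi^2\bigr]'=-2(N\eta-2y)\Phi^2.
\end{equation}

\emph{Step 2: The correction.} We set
\[
X=\phi\,\partial_t+t^{\gamma-1}\psi(y)S,\qquad\psi=\lambda(1-y^2)\Phi^2,\qquad
\lambda=\begin{cases}\frac1{2N^2}&\text{if }y<1,\\[1mm]\frac1{15}&\text{if }y>1.\end{cases}
\]
By \eqref{E:sing} and \eqref{E:ODE}, $\psi$ is absolutely continuous, with $\psi(1)=0$ and $\psi'=O(\Phi^2)$ near $y=1$. At infinity, $\psi=O(y^{-4})$. Property (iii) follows from these facts and Step 1. Property (i) follows from Step 1 and \eqref{E:dil}.

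It remains to prove (ii). Let $\xi_r$ and $\xi_\perp$ be the radial and angular components of $\vec\xi$. By \eqref{E:Q} and \eqref{E:dil},
\begin{align*}
t^{1-\gamma}Q_X(\xi)={}&\Phi\Bigl[\bigl(1-\tfrac1N\bigr)\xi_0^2+\tfrac1N|\vec\xi\,|^2+\eta\,\xi_0\xi_r\Bigr]\\
&-\bigl[(1-\gamma)\psi\,\xi_0+\psi'\,(y\xi_0+\xi_r)\bigr](\xi_0+y\xi_r).
\end{align*}
Write $\xi_0=\xi_++\xi_-$ and $\xi_r=\xi_+-\xi_-$. Put $\beta=\lambda\Phi$ and $\sigma=1-\frac2N=\frac\gamma N\leq\frac13$. Using \eqref{E:ODE} and $N\eta-2y=\gamma\eta-2(y-\eta)$, we obtain
\begin{equation}\label{E:null}
t^{1-\gamma}Q_X(\xi)=\Phi\Bigl[b_+\xi_+^2+2b_0\,\xi_+\xi_-+b_-\xi_-^2+\tfrac1N\xi_\perp^2\Bigr],
\end{equation}
where
\begin{align*}
b_+&=1+\eta+\beta(1+y)^2\bigl[2\gamma\eta-4(y-\eta)-(1-\gamma)(1-y)\bigr],\\
b_-&=1-\eta-\beta(1-y)^2\bigl[2\gamma\eta-4(y-\eta)+(1-\gamma)(1+y)\bigr],\\
b_0&=\sigma-(1-\gamma)\beta(1-y^2).
\end{align*}
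The dimension enters here: only for $d=2$ is $\sigma=O(\gamma)$. In the next two steps we show that, for all $y\neq1$,
\begin{equation}\label{E:goal}
b_+\geq\tfrac15,\qquad b_-\geq\tfrac{14}{15}(1-\eta),\qquad b_+b_-\geq\tfrac{28}{27}b_0^2,\qquad\Phi(1-\eta)\gtrsim\jp y^{-3}.
\end{equation}
Together with \eqref{E:null}, these give the lower bound on $Q_X$ in (ii).

\emph{Step 3: The region $y<1$.} Here $\eta\leq y$. Let $\alpha=\beta(1-y\eta)=\lambda\gamma h$. Since $h\leq\frac\pi4$, we have
\[
\alpha\leq\frac{\pi\gamma}{8N^2}\leq\min\Bigl\{\frac\pi{72},\sigma\Bigr\},\qquad\beta(1-y^2)\leq\alpha,\qquad\beta(y-\eta)\leq\alpha.
\]
In particular $0\leq b_0\leq\sigma$. Next,
\[
(1-y\sin^2\theta)^2-\cos^2\theta\,(1-y^2\sin^2\theta)=(1-y)^2\sin^2\theta\geq0.
\]
As $\gamma\leq1$, this and \eqref{E:Phi} imply
\begin{equation}\label{E:in}
\Phi(1-\eta)\geq\gamma\int_0^{\pi/2}\sin^2\theta\cos\theta\,d\theta=\frac\gamma3.
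\end{equation}

The bracket in $b_-$ is at most $2\gamma y+(1-\gamma)(1+y)\leq1+y$. Therefore
\[
b_-\geq1-\eta-\alpha(1-y)\geq\tfrac{15}{16}(1-\eta).
\]
Using $(1+y)^2\geq4\eta$ and $18\alpha\leq\frac\pi4<\frac45$, we also get
\[
b_+\geq1+\eta-18\alpha+8\gamma\eta^2\beta\geq\tfrac15+\eta+8\gamma\eta^2\beta.
\]
By \eqref{E:in} and $\sigma^2\leq\frac19$,
\[
(1-\eta)b_+\geq\tfrac15(1-\eta^2)+\tfrac43\sigma^2\eta^2\geq\tfrac43\sigma^2.
\]
Thus $b_+b_-\geq\frac54\sigma^2\geq\frac54b_0^2$, and \eqref{E:goal} holds.

\emph{Step 4: The region $y>1$.} By \eqref{E:out},
\[
y(y-\eta)=\zeta^2+\overline{q^2}\qtq{and}y(1-\eta)=y-1+\overline{q^2}.
\]
We use three elementary facts. First, $\zeta\leq\sqrt{\zeta^2+q^2}\leq y$. Second,
\[
(y-1+q^2)^2-q^2(\zeta^2+q^2)=(y-1)^2(1-q^2)\geq0.
\]
Third, the integrand in \eqref{E:out} is $q^{\gamma-1}$ times a decreasing function, so that $\overline{q^2}\leq\frac\gamma{\gamma+2}\leq\frac13$. Since $h(1)=\int_0^1\sqrt{1-q^2}\,q^\gamma\,dq$, these yield
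\begin{equation}\label{E:outb}
\zeta\Phi\leq\frac1{y^2},\qquad\Phi(y-\eta)\leq\frac1{y^2},\qquad\Phi(1-\eta)\geq\frac{\gamma h(1)}{y^3},\qquad\frac2{3y}\leq\eta\leq\frac1y.
\end{equation}
To bound $h(1)$, let $I_\gamma=\int_0^{\pi/2}\cos^\gamma\theta\,d\theta$. Then $h(1)=I_\gamma-I_{\gamma+2}=I_\gamma/N$. By Wallis' identity, $I_\gamma^2\geq I_\gamma I_{\gamma+1}=\frac\pi{2(\gamma+1)}$. As $N^2\geq4(\gamma+1)$, we conclude that $N^2h(1)\geq\sqrt{2\pi}>\frac52$.

The bracket in $b_-$ is at most $2$, because $\eta\leq1$. We also have $1-\eta\geq(y-1)/y$ and $\beta\zeta^2\leq\lambda\zeta/y^2\leq\lambda/2$. Therefore
\[
b_-\geq(1-\eta)(1-2\beta\zeta^2)\geq\tfrac{14}{15}(1-\eta).
\]
Next, by \eqref{E:outb} and $(1+y)^2\geq4y$,
\[
b_+\geq1+\tfrac2{3y}-\tfrac4{15}\bigl(1+\tfrac1y\bigr)^2+8\gamma\eta y\beta\geq\tfrac35+8\gamma\eta y\beta.
\]
The second inequality follows from concavity in $1/y\in[0,1]$. Using \eqref{E:outb} again, and then $\eta^3\geq1-3(1-\eta)$, we obtain
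\[
(1-\eta)b_+\geq\tfrac35(1-\eta)+\tfrac43\sigma^2\eta^3\geq\tfrac43\sigma^2+\tfrac7{45}(1-\eta).
\]
Hence $b_+b_-\geq\frac{56}{45}\sigma^2+\frac{98}{675}(1-\eta)$. On the other hand, $0<b_0\leq\sigma+\lambda\zeta/y^2$ and $\zeta^2/y^4\leq2(1-\eta)$. It follows that
\[
b_0^2\leq\tfrac65\sigma^2+12\lambda^2(1-\eta)=\tfrac65\sigma^2+\tfrac{36}{675}(1-\eta).
\]
This proves \eqref{E:goal}.

Finally, $\dv X=t^{\gamma-1}\Phi\,[1+N\beta(1-y^2)]$. This is positive for $y<1$, and also for $y>1$ because $N\beta\zeta^2\leq\frac1{10}$.
\end{proof}

The next estimate expresses that the Lyapunov functional $W_X$ has finite total variation.

\begin{theorem}[Finite dissipation]\label{T:diss}
For every $x_0\in\R^2$,
\begin{equation}\label{E:diss}
\int_0^T\!\!\int_{\R^2}\frac{t^2\,|\nabla_{t,x}(t^\nu u)|^2}{(t+|x-x_0|)^3}\,dx\,dt\lesssim_u1.
\end{equation}
\end{theorem}

\begin{proof}
We may take $x_0=0$. Let $X^\eps$ be the convolution of $X$ in $x$ with a nonnegative mollifier supported in $B_\eps$. By homogeneity, $X^\eps$ is smooth in $t>0$ as well, and Lemma~\ref{L:ground} applies to it.

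The expressions $\cP Z_X$, $Q_X$, and $\dv X$ are linear in $X$, with coefficients independent of $x$. So property (i) and the signs in (ii) pass to $X^\eps$, and the lower bound in (ii) persists for $t\geq\eps$. Thus $W=W_{X^\eps}$ is nondecreasing. Since $\gamma=2\nu$, we get
\[
\int_\eps^T\!\!\int t^{-1}\jp{x/t}^{-3}|\nabla_{t,x}w|^2\,dx\,dt\lesssim W(T)-\frac2\eps\int_{\eps/2}^\eps W(t)\,dt.
\]
It suffices to bound both terms on the right uniformly in $\eps$.

For $\frac\eps2\leq t\leq\eps$, scaling and (iii) give $|\nabla_{t,x}^kX^\eps|\lesssim\eps^{\gamma-k}\jp{x/\eps}^{-3}$ for $k\leq2$. The second term is therefore bounded by
\[
C_u\,\eps^{\gamma-1}\int_{\eps/2}^\eps\int\jp{x/\eps}^{-3}\bigl(|\nabla_{t,x}u|^2+|u|^{p+2}+\eps^{-2}u^2\bigr)\,dx\,dt.
\]
Cover the plane by discs of radius $\eps$ and apply Lemma~\ref{L:upper} to each. The weight is summable, so this quantity is $\lesssim_u1$.

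At time $T$ we use the identity
\[
t\,\partial_t\dv X=(\gamma+1)\dv X-\nabla\cdot(x\dv X)
\]
and integrate its last term by parts. Every term of $W(T)$ is then controlled by (iii), H\"older's inequality, and the embeddings $H^1(\R^2)\subset L^q(\R^2)$. Mollification does not increase the norms in (iii), so the bound is uniform in $\eps$.
\end{proof}

\section{Behaviour in light cones: The profile}\label{S:cone}

Fix a blowup point and translate it to the origin. From here on, constants may depend on $u$, on this point, and on the parameters $R$ and $\mu$. Let
\[
u_r(t,x)=r^\nu u(rt,rx),
\]
which solves \eqref{E:eqn} with mass $rm$. Write $\Lambda=(\kappa,-\nu\kappa)$ for the data of $\kappa t^{-\nu}$ at $t=1$.

\begin{proposition}\label{P:conv}
After replacing $u$ by $-u$ if necessary, $(u_r,\partial_tu_r)(1)\to\Lambda$ in $\cH_R$ as $r\to0$, for every $R$.
\end{proposition}

\begin{proof}
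Let $w_r=t^\nu u_r$, and let $c(r)$ be its mean over $[\frac12,1]\times B_1$. The function $c(r)$ is continuous, and it is bounded by Lemma~\ref{L:upper}.

Let $K\subset\{t>0\}$ be a compact cylinder containing $[\frac12,1]\times B_1$. By \eqref{E:diss}, $\nabla_{t,x}w_r\to0$ in $L^2(K)$. Poincar\'e's inequality then gives $w_r-c(r)\to0$ in $H^1(K)$.

Suppose $c(r_n)\to c$ along some sequence $r_n\to0$. By Lemma~\ref{L:upper}, $u_{r_n}$ is bounded in $L^{p+2}(K)$, so it converges to $ct^{-\nu}$ in $L^{p+1}(K)$. The limit solves the massless equation, which forces $c\in\{0,\pm\kappa\}$. The set of limit points of $c(r)$ is connected, so $c(r)$ converges to one of these three values.

Consequently $u_r\to ct^{-\nu}$ in $H^1([1,2]\times B_{R+1})$. There are therefore times $t_r\in[1,2]$ at which the data of $u_r-ct^{-\nu}$ tend to zero in $\cH_{R+1}$. Lemma~\ref{L:flow} transfers this convergence to $t=1$, in $\cH_R$. The value $c=0$ is excluded by \eqref{E:lower}.
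\end{proof}

\section{Behaviour in light cones: The rate}\label{S:rate}

Once the solution is known to approach the ODE profile, the rate is determined by the linearization. The scheme below is the usual one in the stability theory of \cite{DS,MZ4,Ost}. We give the details because we need them in $H^1\times L^2$ and with a mass.

Fix $R\geq2$ and $0<\mu<\nu$, and write $\cH=\cH_R$. Given data near $\Lambda$ at $t=1$, solve \eqref{E:eqn} with mass $m$ down to $t=\frac12$ and rescale by $r=\frac12$. This defines a map $\cT_m$ into $\cH$. By Lemma~\ref{L:flow}, $\cT_0$ is $C^1$ and $\cT_m=\cT_0+O(m^2)$. The derivative $\cA=D\cT_0(\Lambda)$ is the corresponding map for the linear equation
\begin{equation}\label{E:lin}
v_{tt}-\Delta v=(\nu+1)(\nu+2)t^{-2}v.
\end{equation}

\begin{lemma}\label{L:spec}
There is an $\cA$-invariant splitting $\cH=E_+\oplus E_0\oplus E_-$ as follows. The space $E_+$ is spanned by the data of $t^{-\nu-1}$, and $\cA=2$ there. The space $E_0$ is spanned by the data of $x_1t^{-\nu-1}$ and $x_2t^{-\nu-1}$, and $\cA=1$ there. On $E_-$, the spectral radius of $\cA$ is less than $2^{-\mu}$.
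\end{lemma}

\begin{proof}
Let $\cA_0$ be the analogous map for the free wave equation. It multiplies the constant data $(1,0)$ by $2^{-\nu}$. On the quotient by these data it has norm at most $2^{-\nu}$, by the energy inequality. So its spectral radius is at most $2^{-\nu}$.

By Duhamel's formula and Rellich's theorem, $\cA-\cA_0$ is compact. The spectrum of $\cA$ in $\{|z|\geq2^{-\mu}\}$ therefore consists of finitely many eigenvalues of finite algebraic multiplicity. Let $E$ be the sum of their generalized eigenspaces. Clearly $E_+\oplus E_0\subset E$, and we must prove equality.

Let $V\in E$ and $\mu<\mu'<\nu$. Then $\|\cA^{-n}V\|\lesssim2^{\mu'n}$. After undoing the scaling, these data generate a single solution $v$ of \eqref{E:lin} on $\{t\geq1,\ |x|<Rt\}$. It satisfies
\begin{equation}\label{E:decay}
\|\nabla_{t,x}v(t)\|_{L^2(B_{Rt})}+t^{-1}\|v(t)\|_{L^2(B_{Rt})}\lesssim t^{-a}
\end{equation}
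with $a=\nu-\mu'>0$.

We claim that if a solution obeys \eqref{E:decay} with some $a>0$, then its spatial derivatives obey \eqref{E:decay} with $a+1$. Indeed, the difference $v^z=v(t,x+z)-v(t,x)$ solves \eqref{E:lin} for $|x|<Rt-|z|$, and its energy tends to zero as $t\to\infty$. Applying the energy inequality from $t=\infty$ gives
\[
\|\nabla_{t,x}v^z(t)\|_{L^2(B_{Rt-|z|})}\lesssim|z|\int_t^\infty s^{-2}\|\nabla v(s)\|_{L^2(B_{Rs})}\,ds\lesssim|z|\,t^{-a-1}.
\]
Letting $z\to0$ proves the claim.

It follows that the rescaled data of $\partial_x^\alpha v$ at time $2^n$ have norm $O(2^{n(\mu'-|\alpha|)})$. Powers of $\cA$ map these to the rescaled data at any fixed earlier dyadic time. Hence $\partial_x^\alpha v=0$ as soon as $2^{|\alpha|-\mu'}>\|\cA\|$.

Thus $v$ is a polynomial in $x$, say of degree $j$. By \eqref{E:lin}, its leading coefficients are linear combinations of $t^{-\nu-1}$ and $t^{\nu+2}$. By \eqref{E:decay}, they are $O(t^{\mu'-\nu-j})$. As $\mu'<1$, this forces $j\leq1$. Then $\Delta v=0$, and the same reasoning shows that every coefficient is a multiple of $t^{-\nu-1}$. So $V\in E_+\oplus E_0$.
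\end{proof}

We equip $\cH$ with an equivalent norm that is additive over this splitting and satisfies $\omega:=\|\cA|_{E_-}\|<2^{-\mu}$. Then $\|\cA\|=2$.

\begin{proof}[Proof of Theorem~\ref{T:ode}]
Let $U_n\in\cH$ be the data of $u_{2^{-n}}$ at $t=1$. By Proposition~\ref{P:conv}, $U_n\to\Lambda$. Moreover, $U_{n+1}=\cT_0U_n+O(4^{-n})$.

For small $b\in\R^2$, let $\Lambda_b$ be the data of the Lorentz boosted solution
\[
\kappa(1-|b|^2)^{1/p}(t+b\cdot x)^{-\nu}.
\]
These are fixed points of $\cT_0$, and they form a surface tangent to $E_0$ at $\Lambda$. For large $n$ we may therefore write $U_n=\Lambda_{b_n}+V_n$ with $V_n\in E_+\oplus E_-$, where $b_n\to0$ and $V_n\to0$. Since $\cT_0$ is $C^1$,
\[
\Lambda_{b_{n+1}}+V_{n+1}=\Lambda_{b_n}+\cA V_n+o(\|V_n\|)+O(4^{-n}).
\]
Projecting onto $E_0$ bounds $b_{n+1}-b_n$, and we deduce
\begin{equation}\label{E:rec}
|b_{n+1}-b_n|+\|V_{n+1}-\cA V_n\|\leq\delta\|V_n\|+C4^{-n}
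\end{equation}
for any $\delta>0$ and all large $n$. Take $\delta\leq\frac14$ with $\omega+2\delta<2^{-\mu}$.

Let $v_n^\pm$ be the norms of the components of $V_n$ in $E_\pm$. By \eqref{E:rec}, the quantity $z_n=v_n^+-v_n^--2C4^{-n}$ satisfies $z_{n+1}\geq\frac32z_n$ for large $n$. As $z_n\to0$, we must have $z_n\leq0$. Returning to \eqref{E:rec}, we find
\[
v_{n+1}^-\leq(\omega+2\delta)v_n^-+O(4^{-n}).
\]
Hence $\|V_n\|\lesssim2^{-\mu n}$. Summing the increments of $b_n$ and using $b_n\to0$ gives $|b_n|\lesssim2^{-\mu n}$. Therefore
\begin{equation}\label{E:rate}
\|U_n-\Lambda\|\lesssim2^{-\mu n}.
\end{equation}
Lemma~\ref{L:flow} extends this bound to the times between consecutive powers of two. Undoing the time reversal completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:power}]
Take $R=2$. For $x_1\in\R^2$, let $U_j(x_1)\in\cH$ be the data of $u$ at time $2^{-j}$, rescaled about the point $x_1$. Put $\epsilon_j=\|U_j(x_1)-\Lambda\|$.

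Suppose $|x_1|\leq2^{-n-1}$. The disc of radius $2^{-n}$ about $x_1$, at time $2^{-n-1}$, lies in the domain of dependence of $B_{2^{1-n}}$ at time $2^{-n}$. So \eqref{E:rate} and Lemma~\ref{L:flow} give $\epsilon_{n+1}\lesssim2^{-\mu n}$, uniformly in $x_1$.

Fix $\delta>0$. As $\|\cA\|=2$, there is a small $\epsilon_*>0$ such that
\[
\epsilon_{j+1}\leq2^{1+\delta}\epsilon_j+C4^{-j}\qtq{whenever}\epsilon_j\leq\epsilon_*\text{ and $j$ is large.}
\]
By induction, $\epsilon_k\leq\epsilon_*$ provided $k>n$ and
\begin{equation}\label{E:kn}
(1+\delta)(k-n)\leq\mu n-C_0,
\end{equation}
where $C_0$ is a large constant.

Given a small $t>0$, choose $k$ with $2^{-k-1}<t\leq2^{-k}$, and let $n$ be the least integer satisfying \eqref{E:kn}. Then $2^{-n}/t\sim t^{-\mu/(1+\delta+\mu)}$. If $\epsilon_*$ is small enough, Lemma~\ref{L:flow} shows that the rescaled solution at time $t$ is close to the ODE solution on the disc $|x-x_1|\leq t$. Hence
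\[
\int_{|x-x_1|\leq t}|u(t,x)|^p\,dx\gtrsim1\qtq{for all}|x_1|\leq2^{-n-1}.
\]
We can choose $\gtrsim(2^{-n}/t)^2$ disjoint discs of this kind, and so
\[
\|u(t)\|_{L^p}\gtrsim t^{-\frac2p\cdot\frac\mu{1+\delta+\mu}}.
\]
As $\mu\uparrow\frac2p$ and $\delta\downarrow0$, the exponent tends to $-\frac4{p(p+2)}$. The bound on the $\dot H^{s_c}$ norm follows by Sobolev embedding.
\end{proof}

\end{document}
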